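# Non-free sections of Fano fibrations in large characteristic, and the Batyrev–Manin bound over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lehmann, Riedl and Tanimoto proved over $\mathbb C$ that non-free components of large degree in the space of sections of a Fano fibration are explained by varieties of Fujita invariant at least $1$. We prove such a classification in all sufficiently large characteristics. The bound on the characteristic does not depend on the degree of the sections, the base curve or the integral model. The classification follows from a structure theorem for arbitrary families of curves in projective space. As a consequence we obtain the Batyrev–Manin upper bound, with a loss of $O(1/\log q)$ in the exponent, for all smooth projective varieties of positive Fujita invariant over global function fields of large characteristic.

## 1. Introduction

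Unless stated otherwise, $k$ is an algebraically closed field, $B$ is a smooth projective curve of genus $g$ over $k$, and $K=k(B)$. A point $x\in\mathbb P^N(K)$ is a morphism $B\to\mathbb P^N$, and its height is $h(x)=\deg x^*\mathcal O(1)$. The height $h(Y)$ of a subvariety is the height of its Chow form.

A *resolution* of a geometrically integral projective variety $Y$ is a birational morphism $\tilde Y\to Y$ with $\tilde Y$ smooth and projective. If one exists and $L$ is ample on $Y$, the *Fujita invariant* is
$$a(Y,L)=\min\{a: K_{\tilde Y}+aL\text{ is pseudo-effective}\}.$$
We call $Y$ *adjoint rigid* if $K_{\tilde Y}+a(Y,L)L$ has Iitaka dimension $0$. Neither notion depends on the resolution, in any characteristic. For $Y\subset\mathbb P^N$ we write $a(Y)=a(Y,\mathcal O(1))$.

A *Fano fibration* is a morphism $\pi:\mathcal X\to B$ from a smooth projective variety whose generic fibre $X$ is a smooth, geometrically integral Fano variety. A section $C$ is *relatively free* if $T_{\mathcal X/B}|_C$ is globally generated and has no $H^1$. This holds when its minimal Harder–Narasimhan slope satisfies $\mu^{\min}\ge 2g$.

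### Previous results

Over $\mathbb C$, Lehmann, Riedl and Tanimoto [LRT, Theorems 1.3 and 1.7] classify the non-free components of $\operatorname{Sec}(\mathcal X/B)$ of large degree. Either the sections sweep out a proper subvariety of Fujita invariant at least $1$, or subfamilies of bounded codimension become free on adjoint rigid varieties of Fujita invariant $1$. The case of $\operatorname{Mor}(B,X)$ is refined in [LRT2]. Jovinelly, Lehmann and Riedl [JLR] show that the Fujita invariant of a uniruled variety is the exact growth rate of the dimension of dominant families of curves on it. All of this is in characteristic $0$.

Lehmann and Tanimoto [LT] formulate analogous conjectures in characteristic $p$, and write that these "seem out of reach". The results I know of in characteristic $p$ concern special classes of varieties. These include del Pezzo surfaces and fibrations [BLRT, Gl, Ta], cubic hypersurfaces and intersections of two quadrics [Gl, Cub], and hypersurfaces of low degree [BS].

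For an arbitrary Fano fibration over a number field, [LRT, Theorem 1.11] bounds the number of sections of degree at most $d$ modulo $p$. There $d$ is fixed while $p\to\infty$, so no bound results for a fixed $p$ as $d\to\infty$.

### New results

Let $M\subset\operatorname{Mor}(B,\mathbb P^N)$ be an irreducible locally closed subvariety. A *covering subfamily* of $M$ is an irreducible closed subvariety $M'\subset M_\ell$ that dominates $M$, where $\ell/k$ is an algebraically closed extension. Thus $M'$ is the geometric generic member of a family of subvarieties covering $M$. It *sweeps out* the Zariski closure $Y\subset\mathbb P^N_{\ell(B)}$ of the set $M'(\ell)\subset\mathbb P^N(\ell(B))$.

**Theorem A.** For every $N\ge1$ and $\varepsilon>0$ there is a constant $c=c(N,\varepsilon)$ with the following property. Suppose that $\operatorname{char}k$ is $0$ or larger than $c$. Let $t\ge g+1$, and let $M\subset\operatorname{Mor}(B,\mathbb P^N)$ be an irreducible family of maps of degree $d\ge ct$ with $\dim M\ge\varepsilon d$.

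Then $M$ has a covering subfamily $M'$ sweeping out a geometrically integral variety $Y$, of positive dimension and degree at most $c$, such that:

1. There is a smooth quasi-projective $B_\ell$-scheme $\mathcal Y$, with a morphism to $\mathbb P^N$, whose generic fibre is a resolution of $Y$. The generic member of $M'$ lifts to a section $\tilde x$ of $\mathcal Y$ with $\mu^{\min}(\tilde x^*T_{\mathcal Y/B})\ge 2t$.
2. The number $a(Y)$ is a positive rational with denominator at most $c$, and
$$\dim M+\frac{h(Y)+\operatorname{codim}M'}{c}\ \le\ a(Y)\,d+ct .$$
3. If $\dim M\ge a(Y)d-t$, then $Y$ is adjoint rigid.

**Theorem B.** For all $n,m\ge1$ there is a constant $c=c(n,m)$ with the following property. Suppose that $\operatorname{char}k$ is $0$ or larger than $c$. Let $\pi:\mathcal X\to B$ be a Fano fibration with $\dim X=n$ and $-mK_X$ very ample. Fix an embedding $X\subset\mathbb P^{2n+1}_K$ with $\mathcal O(1)=-mK_X$. Then there is a constant $\kappa$ such that the following holds for every $t\ge\kappa$.

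Let $M\subset\operatorname{Sec}(\mathcal X/B)$ be an irreducible family of sections that are not relatively free, of degree $d=-K_{\mathcal X/B}\cdot C\ge ct$. Assume $\dim M\ge d-t$; this is automatic if $M$ is a component. Then $M$ has a covering subfamily $M'$ sweeping out a proper subvariety $Y\subsetneq X_{\ell(B)}$ of degree at most $c$. The generic member of $M'$ is relatively free on a smooth model of $Y$ as in Theorem A(1), and one of the following holds:

- **(i)** $a(Y,-K_X)>1$.
- **(ii)** $a(Y,-K_X)=1$, $Y$ is adjoint rigid, $h(Y)\le ct$, and $\operatorname{codim}M'\le ct$.

Suppose further that $\operatorname{char}k$ is $0$ or larger than a constant depending only on $n$, $m$ and $(-K_X)^n$. Then there are a proper closed subset $X^{\rm exc}\subset X$ and a bounded family of subvarieties of $X$, both independent of $M$ and $t$, with the following properties. The total space of the family is finite étale over $X\setminus X^{\rm exc}$. Every $Y$ as above that is not contained in $X^{\rm exc}$ satisfies (ii) and belongs to the family.

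**Theorem C.** Fix $N$, $e$ and a rational number $a>0$. There is a constant $c=c(N,e,a)$ with the following property. Let $B$ be a smooth projective geometrically connected curve of genus $g$ over any field $k_0$ of characteristic $0$ or larger than $c$. Let $X\subset\mathbb P^N_{k_0(B)}$ be smooth and geometrically integral, of positive dimension and degree at most $e$, with $a(X)\le a$. Then there is a proper closed subset $X^{\rm exc}\subset X$ such that, for all $d\ge0$:

1. The space of points of $X\setminus X^{\rm exc}$ of height $d$ has dimension at most $ad+c(g+1)$.
2. If $k_0=\mathbb F_q$, then
$$\#\{x\in (X\setminus X^{\rm exc})(\mathbb F_q(B)):h(x)\le d\}\ \le\ q^{c(g+1)}\,\bigl(e^{N+1}q^{a}\bigr)^d .$$

In particular, the bound $O(q^{(a+\varepsilon)d})$ predicted by Batyrev and Manin [BM] holds once $p>c$ and $q\ge e^{(N+1)/\varepsilon}$. For the reductions of a Fano fibration over a number field, one can therefore fix a large prime and let the height tend to infinity.

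For components $M$ and $t=\kappa$, Theorem B carries the classification of [LRT] to characteristic $p$. Our $Y$ has the properties (a)–(d) of the variety $\mathcal W$ in [LRT, Theorem 1.3(2)], and is bounded as in [LRT, Theorem 1.7(2)]. Theorem B also covers all families of dimension at least $(1-1/c)d$, for $d$ large. Theorem A needs no ambient variety, and so no Fano hypothesis.

Some restriction on the characteristic is necessary. The Fermat quartic surface has Fujita invariant $0$ but is unirational for $p\equiv3\pmod 4$ [Sh]. For each such $p$, the conclusion of Theorem C(1) fails when $a$ is small.

The constants are not made explicit. Two statements of [LRT] are not claimed here in characteristic $p$: the assertion about the Stein factorization of the evaluation map, for which we substitute the fixed cover in Theorem B, and the assertion that all non-dominant components lie in one closed subset.

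### Method

The proof in [LRT] uses generic smoothness on moduli spaces of unbounded dimension, which fails in characteristic $p$. Our substitute comes from Bézout's theorem. A moduli problem of height $H$ has degree at most $C^H$, while a corank $\gamma$ of a differential forces an inseparable degree of at least $p^\gamma$. So generic smoothness holds up to an error $O(H/\log p)$. We apply this at several scales $H$.

We also use the determinant method [HB], Viehweg's fibre product trick [Vi], and the idea from [LRT] of following sections through many general points. Deducing point counts from dimension bounds and Bézout's theorem is the strategy of Glas [Gl].

## 2. Preliminaries

### Quoted results

**(F1)** [HS, Proposition 2.3]. Define the degree of a closed subset of $\mathbb A^R$ as the sum of the degrees of its components. Then $\deg(V\cap V_1\cap\dots\cap V_m)\le\deg V\cdot(\max_j\deg V_j)^{\dim V}$. In particular, a set defined by equations of degree at most $e$ has degree at most $e^R$, and $\#(V\cap\mathbb F_q^R)\le\deg V\cdot q^{\dim V}$.

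**(F2)** [Kl, Corollaire 6.11]. Geometrically integral subvarieties of $\mathbb P^l$ of bounded degree, over arbitrary fields, have finitely many Hilbert polynomials.

The remaining results are over an algebraically closed field of characteristic $0$.

**(F3)** [AK, Theorems 0.3 and 2.1, §§3 and 6]. Let $U_0\to W_0$ be a surjection of projective varieties with geometrically integral generic fibre.

- (a) After projective birational modifications it becomes a toroidal morphism $f:U\to W$ of smooth varieties, with simple normal crossing boundaries $D_W$ and $D_U=f^{-1}(D_W)_{\rm red}$. In particular $T_U(-\log D_U)\to f^*T_W(-\log D_W)$ is surjective.
- (b) There are a generically finite surjection $W'\to W_0$, with $W'$ smooth and projective, and a projective modification $U'$ of the main component of $U_0\times_{W_0}W'$, such that $U'\to W'$ is flat with reduced fibres and all its fibre powers have rational Gorenstein, hence canonical, singularities.

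**(F4)** [BCHM]. A projective klt pair $(V,\Delta)$ with $\Delta$ big and $K_V+\Delta$ pseudo-effective has a good minimal model.

**(F5)** (Viehweg, Campana; see [Fu, Theorem 1.1].) Let $(V,\Delta)$ be a projective klt pair and $f:V\to W$ a surjection onto a smooth projective variety. If $m(K_V+\Delta)$ is Cartier, then $\mathcal G=f_*\mathcal O(m(K_{V/W}+\Delta))$ is weakly positive. In particular, for $A$ ample, $(\operatorname{Sym}^\beta\mathcal G)^{**}\otimes A^\beta$ is generically globally generated for some $\beta>0$.

**(F6)** [LST, Lemma 4.8 and Theorem 4.19]. Let $X\subset\mathbb P^N$ be smooth. A general member $Y$ of a dominant family of subvarieties has $a(Y)\le a(X)$. If $a(X)>0$, then the adjoint rigid subvarieties with $a(Y)=a(X)$ that are not contained in a certain proper closed subset belong to finitely many projective families in $\operatorname{Hilb}(X)$. The total space of each family is dominant and generically finite over $X$.

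We call a divisor *$\mathbb Q$-effective* if some positive multiple has a nonzero section. We write $L$ for pullbacks of $\mathcal O(1)$.

**Lemma 1.** Let $Y\subset\mathbb P^N_F$ be geometrically integral of positive dimension, with $\operatorname{char}F=0$ and $a=a(Y)>0$. Then $a\in\mathbb Q$ and $K_{\tilde Y}+aL$ is $\mathbb Q$-effective. Spread out $\tilde Y\to Y$ over a finitely generated subring of $F$. Then over a dense open subset of its spectrum, every geometric fibre has Fujita invariant $a$, and is adjoint rigid if and only if $Y$ is.

*Proof.* We may assume that $F$ is algebraically closed. Apply (F4) to a general $\Delta\sim_{\mathbb R}aL$. This gives a birational contraction $\tilde Y\dashrightarrow Y'$ and a semiample fibration $Y'\to T$. Since $K_{\tilde Y}+aL$ is not big, $\dim T<\dim Y$.

General complete intersection curves in general fibres of $Y'\to T$ avoid any given subset of codimension two. They therefore give a covering family of curves $\gamma$ on $\tilde Y$ with
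$$(K_{\tilde Y}+aL)\cdot\gamma=0<L\cdot\gamma .$$
Hence $a$ is rational, and $K_{\tilde Y}+aL$ is $\mathbb Q$-effective by (F4). A nonzero section and this covering family both spread out, and together they determine the Fujita invariant of each fibre.

If $Y$ is not adjoint rigid, two independent sections of a multiple of $K_{\tilde Y}+aL$ spread out. If $Y$ is adjoint rigid, then $T$ is a point and the curves $\gamma$ join two general points. This property also spreads out. A member of $|m(K+aL)|$ through a general point would then contain all the curves $\gamma$ through that point, which is impossible. So $h^0(m(K+aL))\le1$ on each fibre. ∎

### Sequences

We will argue by contradiction with sequences of counterexamples indexed by $i\in\mathbb N$. Fix a non-principal ultrafilter. Every assertion is meant for almost all $i$ with respect to it, and we suppress the index $i$. The symbols $O$, $o$ and $\asymp$ refer to the ultrafilter. For positive sequences, either $A=O(A')$ or $A'=o(A)$.

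A finite diagram of varieties and coherent sheaves over an ultraproduct of fields $F_i$ is defined over a finitely generated subring $R$. The inclusion of $R$ lifts to homomorphisms $R\to F_i$, and these avoid any given proper closed subset of $\operatorname{Spec}R$. So the diagram gives diagrams over the $F_i$ with the same constructible properties. We call this *transfer*, and use the same letters on both sides. Conversely, by (F2), a sequence of geometrically integral subvarieties of $\mathbb P^l$ of degree $O(1)$ is the transfer of such a subvariety over the ultraproduct.

## 3. A positivity statement in characteristic zero

Let $\mathbf k$ be algebraically closed of characteristic $0$. Let $Y\subset\mathbb P^N_F$ be geometrically integral of positive dimension, where $F$ is generated over $\mathbf k$ by the Hilbert point of $Y$. Choose $f:U\to W$ as in (F3a), with $\mathbf k(W)=F$ and with a morphism $U\to\mathbb P^N$ making the generic fibre a resolution of $Y$. Put
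$$T_f=\ker\bigl(T_U(-\log D_U)\to f^*T_W(-\log D_W)\bigr),$$
$$K_f=-c_1(T_f)=K_U+D_U-f^*(K_W+D_W).$$

**Proposition 2.** Let $a\ge a(Y)$ be a positive rational number, and let $A$ be ample on $W$. Then $K_f+aL-\delta f^*A$ is $\mathbb Q$-effective for some $\delta>0$.

*Proof.* Apply (F3b) to $f$. We get $f':U'\to W'$, with maps $\tau:W'\to W$ and $\psi:U'\to U$. Let $A'$ be ample on $W'$. Let $f_n:U_n\to W'$ be the $n$-th fibre power of $f'$, and let $L_n$ be the sum of the $n$ pullbacks of $L$.

For $n$ large, the forms of a fixed large degree that vanish at $n$ independent generic points of $Y$ are exactly those vanishing on $Y$. So these points determine the Hilbert point of $Y$, and $U_n\to(\mathbb P^N)^n$ is generically finite onto its image. Thus $L_n$ is base point free and big. Applying Kodaira's lemma to a small multiple of $L_n$ and Bertini's theorem to the rest, we can write
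$$aL_n\sim_{\mathbb Q}\Delta+\eta f_n^*A',\qquad \eta>0,\quad (U_n,\Delta)\text{ klt}.$$

Take $m$ sufficiently divisible, with $m\eta\ge2$. The sheaf $\mathcal F=f'_*\mathcal O(m(K_{U'/W'}+aL))$ is nonzero, by Lemma 1 if $a=a(Y)$ and by bigness otherwise. It is locally free outside a subset of codimension two. There, flat base change and the projection formula give
$$f_{n*}\mathcal O(m(K_{U_n/W'}+\Delta))\cong\mathcal F^{\otimes n}\otimes A'^{-m\eta}.$$
By (F5), $(\operatorname{Sym}^\beta(\mathcal F^{\otimes n}))^{**}\otimes A'^{-\beta(m\eta-1)}$ is generically globally generated for some $\beta$. Multiplication of sections then gives a nonzero section of
$$\beta nm(K_{U'/W'}+aL)-\beta(m\eta-1)f'^*A'.$$
This section extends over all of $U'$, because $f'$ is flat and $U'$ is normal. Hence $K_{U'/W'}+aL-\delta\psi^*f^*A$ is $\mathbb Q$-effective for some $\delta>0$.

It remains to show that $\psi_*(\psi^*K_f-K_{U'/W'})$ is effective up to linear equivalence. Put $D_{W'}=\tau^{-1}(D_W)_{\rm red}$ and $D_{U'}=f'^*D_{W'}$. Since $f'$ is flat with reduced fibres, $D_{U'}=\psi^{-1}(D_U)_{\rm red}$. Pulling back logarithmic forms gives effective divisors $R_\tau$ and $R_\psi$ with
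$$K_{W'}+D_{W'}=\tau^*(K_W+D_W)+R_\tau,\qquad K_{U'}+D_{U'}=\psi^*(K_U+D_U)+R_\psi.$$
So $\psi^*K_f-K_{U'/W'}=f'^*R_\tau-R_\psi$.

Let $P$ be a prime divisor not contracted by $\psi$. If $P\subset D_{U'}$, then $P$ does not occur in $R_\psi$, by the tame ramification formula. Otherwise its generic point lies over $W\setminus D_W$, where $f$ is smooth. Then $U'\to U\times_WW'$ is an isomorphism at that point, so $R_\psi$ and $f'^*R_\tau$ agree along $P$. Thus $\psi_*(f'^*R_\tau-R_\psi)\ge0$. ∎

## 4. Interpolation

In §§4–6 we have a sequence of triples $(k,B,\Omega)$. Here $\Omega/k$ is algebraically closed of finite transcendence degree, and $\operatorname{char}k_i$ is $0$ or larger than $i$.

A *constant field* is a sequence of algebraically closed fields $k\subset\ell\subset\Omega$. We put $\operatorname{td}\ell=\operatorname{trdeg}(\ell/k)$. A line bundle on $B_\Omega$ is defined over a constant field with $\operatorname{td}\le g$. So a point of $\mathbb P^l(\Omega(B))$ of height $H$ is defined over one with
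$$\operatorname{td}\le (l+1)(H+1)+g. \tag{1}$$

For $z\in\mathbb P^l(\Omega(B))$, let $\operatorname{Loc}(z/\ell)$ be the closure of the image of $z$ in $\mathbb P^l_{\ell(B)}$.

**Lemma 3.** The variety $Z=\operatorname{Loc}(z/\ell)$ is geometrically integral and has a dense set of $\ell(B)$-points of height $h(z)$. For all but finitely many $b\in B(k)$, we have $\operatorname{trdeg}(\ell(z(b))/\ell)=\dim Z$.

*Proof.* The first claim holds because $\Omega(B)/\ell(B)$ is a regular extension. Let $V$ be the closure of $z$ in $\operatorname{Mor}(B_\ell,\mathbb P^l)$, and let $\mathcal Z$ be the closure of $Z$ in $\mathbb P^l\times B_\ell$. The evaluation map $V\times B\to\mathcal Z$ is dominant, so $V(\ell)$ is dense in $Z$. Its image contains a dense open subset of $\mathcal Z$, which meets all but finitely many fibres $\mathcal Z_b$ in dimension $\dim Z$. ∎

**Lemma 4.** Fix $l$. Let $\ell^-\subset\ell^+$ be constant fields, and let $z\in\mathbb P^l(\ell^+(B))$ have height $H$, with $1+\operatorname{td}\ell^-=o(H)$. Among the constant fields $\ell^-\subset\ell\subset\ell^+$ with $\operatorname{td}\ell=o(H)$, choose one for which $Z=\operatorname{Loc}(z/\ell)$ has the least dimension $s$.

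Suppose $s>0$. Let $\phi_1,\dots,\phi_s$ be ratios of coordinates of $z$ that are algebraically independent over $\ell(B)$. Then:

- (a) Outside any prescribed finite set, there are $n\asymp H$ distinct points $b_1,\dots,b_n\in B(k)$ such that the $ns$ values $\phi_\lambda(b_\nu)$ are algebraically independent over $\ell$.
- (b) $\deg Z=O(1)$.

*Proof.* (a) We choose the points one at a time. Let $\ell^\nu\subset\ell^+$ be the algebraic closure of $\ell(z(b_1),\dots,z(b_\nu))$. As long as $\operatorname{Loc}(z/\ell^\nu)$ has dimension $s$, it is the base change of $Z$. Lemma 3, applied to $z$ and to $(1:\phi_1:\dots:\phi_s)$, then lets us choose a new point $b_{\nu+1}$ such that the $\phi_\lambda(b_{\nu+1})$ form a transcendence basis of $\ell^{\nu+1}/\ell^\nu$. We also require $(z(b_{\nu+1}),b_{\nu+1})$ to be a smooth point of $\mathcal Z$, which excludes only finitely many choices.

The process stops, because $\operatorname{td}\Omega$ is finite. Let $n+1$ be the first index at which the dimension drops. By minimality, $\operatorname{td}\ell^{n+1}=\operatorname{td}\ell+(n+1)s$ is not $o(H)$. So $H=O(n)$. After discarding the later points, $n\asymp H$.

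(b) Fix $i$ and work over $\ell^n$. The point $z$ is still generic in $Z$, and its graph passes through $n$ smooth rational points of $\mathcal Z$. For large $m$, take a line bundle $\mathcal A$ of degree $mH$ on $B$, and put $\mu=\lfloor2mH/n\rfloor+1$.

A nonzero section of $\mathcal O(m)\boxtimes\mathcal A$ on $\mathcal Z$ pulls back along the graph of $z$ to a nonzero section of a line bundle of degree $2mH<n\mu$. So it cannot vanish to order $\mu$ at all $n$ points. Consider the combinations, with coefficients in $H^0(\mathcal A)$, of monomials that are linearly independent on $Z$. Counting conditions gives
$$\Bigl(\deg Z\,\frac{m^s}{s!}+O(m^{s-1})\Bigr)(mH+1-g)\le n\binom{\mu+s}{s+1}.$$
Letting $m\to\infty$, we find $\deg Z\le\frac{2}{s+1}(2H/n)^s=O(1)$. ∎

## 5. Interpolation implies positivity

**Lemma 5.** Let $V\subset\mathbb A^R$ be a reduced irreducible component of a closed set defined by equations of degree at most $e$, over an algebraically closed field $\ell$ of characteristic $p$. Let $\theta$ be a linear map on $\mathbb A^R$. At a general point of $V$,
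$$\operatorname{rank}d(\theta|_V)\ \ge\ \dim\theta(V)-R\log_pe .$$
In characteristic $0$ there is no error term.

*Proof.* Choose $\dim\theta(V)$ coordinates of $\theta$ that are algebraically independent on $V$. Extend them by linear forms to a transcendence basis $y_1,\dots,y_v$ of $E=\ell(V)$, and put $E_0=\ell(y_1,\dots,y_v)$.

We have $[E:E_0]\le\deg V$. Indeed, multiplying a polynomial basis of $E/E_0$ by monomials in the $y_j$ shows that the affine Hilbert function of $V$ is at least $[E:E_0]\,m^v/v!+O(m^{v-1})$.

Let $\gamma$ be the codimension of the span of the $dy_j$ in $\Omega^1_{E/\ell}$. Then $\gamma=\dim\Omega^1_{E/E_0}$, so by (F1),
$$p^\gamma=[E:E_0E^p]\le[E:E_0]\le\deg V\le e^R.$$
The linear relations among the $dy_j$ form a space of dimension $\gamma$, and the lemma follows. ∎

Now let $H$ be a sequence with $g+1=o(H)$, and let $\ell$ be a constant field. Call a vector bundle on $B_\ell$ *small* if it is a direct sum of $O(1)$ line bundles of degree $O(H)$. A *polynomial map* of small bundles is a $B_\ell$-morphism of total spaces, given on the fibres by polynomials of degree $O(1)$. Differentials of such maps are taken along the fibres.

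**Proposition 6.** Let $P:\mathcal V\to\mathcal V'$ and $A_0,\dots,A_s:\mathcal V\to\mathcal A$ be polynomial maps of small bundles, with $s\ge1$ fixed and $\mathcal A$ of rank one. Put $\Phi=(A_1/A_0,\dots,A_s/A_0)$. Let $z\in H^0(B_\Omega,\mathcal V)$ satisfy $P(z)=0$, and put $\mathcal T=\ker(dP_z:\mathcal V\to\mathcal V')$.

Suppose there are $n\asymp H$ distinct points $b_\nu\in B(k)$, with $A_0(z)(b_\nu)\ne0$, such that the coordinates of the vectors $\Phi(z)(b_\nu)$ have transcendence degree at least $ns-o(H)$ over $\ell$. Then the sheaf $\mathcal J=d\Phi_z(\mathcal T)\subset\Omega(B)^s$ has rank $s$, and
$$\mu^{\min}(\mathcal J)\ge n-o(H).$$

*Proof.* The point $z$ need not be generic in a component of $\{P=0\}$. We therefore include the destabilizing quotient in the moduli problem.

If $\operatorname{rank}\mathcal J<s$, put $\mathcal Q=0$. Otherwise let $\mathcal Q$ be the last Harder–Narasimhan quotient of $\mathcal J$; we may assume $\mu(\mathcal Q)\le n$. Let $\mathcal T_1=\ker(\mathcal T\to\mathcal Q)$. Write $s-\rho$ for the rank of $d\Phi_z(\mathcal T_1)$. In both cases $\rho\ge1$.

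Both $\mathcal T$ and $\mathcal T_1$ are subbundles of $\mathcal V$, so their degrees are at most $O(H)$. Their degrees are also at least $-O(H)$, because $\mathcal V/\mathcal T$ embeds in $\mathcal V'$ and $\deg\mathcal Q\le ns$. Enlarging $\ell$ by transcendence degree at most $2g=o(H)$, we may assume that $\mathcal D=\det\mathcal T$ and $\mathcal D_1=\det\mathcal T_1$ are defined over $\ell$.

Consider the affine space over $\ell$ of tuples $(z^*,\xi,\xi_1,\theta)$, where
$$z^*\in H^0(\mathcal V),\quad \xi\in H^0\bigl(\wedge^{\operatorname{rk}\mathcal T}\mathcal V\otimes\mathcal D^{-1}\bigr),\quad \xi_1\in H^0\bigl(\wedge^{\operatorname{rk}\mathcal T_1}\mathcal V\otimes\mathcal D_1^{-1}\bigr),\quad\theta\in\mathbb A^{ns}.$$
It has dimension $O(H)$. Let $\mathcal M$ be the subset defined by the following conditions.

1. $P(z^*)=0$, $A_0(z^*)(b_\nu)\ne0$, and $A_\lambda(z^*)(b_\nu)=\theta_{\lambda\nu}A_0(z^*)(b_\nu)$.
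2. $\xi$ and $\xi_1$ are nowhere vanishing and decomposable, and the subbundles they define satisfy $\mathcal T_1^*\subset\mathcal T^*$.
3. $dP_{z^*}$ kills $\mathcal T^*$ and has generic rank at least $\operatorname{rk}\mathcal V-\operatorname{rk}\mathcal T$. Thus $\mathcal T^*=\ker dP_{z^*}$.
4. The bundle map $(A_0\,dA_\lambda-A_\lambda\,dA_0)_\lambda$ at $z^*$ has rank at most $s-\rho$ on $\mathcal T_1^*$.

The equations involving $\theta$ have bounded degree. Every other closed condition is the vanishing of polynomials of bounded degree in the components of $z^*,\xi,\xi_1$, with coefficients in $\ell(B)$. Expanding in an $\ell$-basis of $\ell(B)$ turns these into equations of bounded degree on our affine space. The remaining conditions are open. So $\mathcal M$ is open in a closed set defined by equations of degree $O(1)$.

Our data give an $\Omega$-point of $\mathcal M$. Let $V$ be a component containing it. Then $\dim\theta(V)\ge ns-o(H)$. The characteristic is $0$ or tends to infinity, so Lemma 5 gives
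$$\operatorname{rank}d\theta\ge ns-o(H)$$
at a general point of $V$.

A tangent vector at that point has $\dot z\in H^0(\mathcal T^*)$ and $\dot\theta_\nu=d\Phi_{z^*}(\dot z)(b_\nu)$. If $\dot z\in H^0(\mathcal T_1^*)$, then by condition 4 each $\dot\theta_\nu$ lies in a fixed subspace of dimension at most $s-\rho$. Hence
$$\operatorname{rank}d\theta\le n(s-\rho)+h^0(\mathcal T^*/\mathcal T_1^*).$$
By semicontinuity on $V$, we conclude that $h^0(\mathcal Q)\ge n\rho-o(H)$.

In particular $\mathcal Q\ne0$. So $\mathcal J$ has rank $s$, and $\mathcal Q$ is semistable of rank $\rho$. For any point $b$, the bundle $\mathcal Q(-(\lfloor\mu(\mathcal Q)\rfloor+1)b)$ has no sections. Therefore $h^0(\mathcal Q)\le\rho(\mu(\mathcal Q)+1)$, which gives $\mu(\mathcal Q)\ge n-o(H)$. ∎

## 6. Proof of Theorem A

Suppose the theorem fails for some $N$ and $\varepsilon$. For each $i$, choose a counterexample $(k,B,t,M)$ to the statement with $c=i$. Then $g+1\le t=o(d)$. We will prove the conclusions for almost all $i$ with one fixed constant, which is a contradiction.

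Let $\Omega=\overline{k(M)}$, and let $x\in\mathbb P^N(\Omega(B))$ be the generic member of $M$. For a constant field $\ell$, the closure of $x$ in $M_\ell$ is a covering subfamily. It has codimension $\operatorname{td}\ell$ and sweeps out $\operatorname{Loc}(x/\ell)$.

Let $\mathbf k$, $\mathbf K_\ell$ and $\mathbf K$ be the ultraproducts of the fields $k$, $\ell(B)$ and $\Omega(B)$. They have characteristic $0$, and $\mathbf k$ is algebraically closed. We use two observations.

- The elements of $\mathbf K$ of height $O(H)$ form a subfield containing $\mathbf k$.
- Let $W$ be a projective model of a subfield of $\mathbf K$ that is finitely generated over $\mathbf k$. Transfer gives a morphism $w:B_\Omega\to W$, whose image is not contained in any given proper closed subset of $W$. So $D\cdot w\ge0$ for each $\mathbb Q$-effective $\mathbb Q$-Cartier divisor $D$.

### Step 1. A flag of varieties of bounded degree

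Among the constant fields with $\operatorname{td}=O(t)$, choose $\ell_*$ so that $\dim\operatorname{Loc}(x/\ell_*)$ is least.

We construct constant fields $\Omega=\ell_0\supset\ell_1\supset\cdots$, all containing $\ell_*$, such that each $Y_j=\operatorname{Loc}(x/\ell_j)$ has degree $O(1)$. We start with $Y_0=\{x\}$. Given $\ell_j$, let $w_j$ be the Hilbert point of $Y_j$. Let $H_j$ be its height in a fixed projective embedding of the Hilbert scheme over $\mathbb Z$. Thus $w_0=x$ and $H_0=d$.

If $H_j=O(t)$, we stop. By (1), $w_j$ is then defined over a constant field $\ell$ with $\ell_*\subset\ell\subset\ell_j$ and $\operatorname{td}\ell=O(t)$.

Otherwise $t=o(H_j)$. Apply Lemma 4 to $w_j$ and $\ell_*\subset\ell_j$. This gives a field $\ell_{j+1}$ and a variety $Z_j=\operatorname{Loc}(w_j/\ell_{j+1})$. If $\dim Z_j=0$, we stop and put $\ell=\ell_{j+1}$. Again $w_j$ is defined over $\ell$.

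Suppose $\dim Z_j>0$. Then $Z_j$ has bounded degree, so it is cut out by the forms of some fixed degree that vanish on it. By Lemma 3, these are the forms vanishing at $O(1)$ suitable points of $Z_j(\ell_{j+1}(B))$ of height $H_j$. So $Z_j$ is defined over a field $G_j\subset\mathbf K_{\ell_{j+1}}$, finitely generated over $\mathbf k$, whose elements have height $O(H_j)$.

The universal family over $Z_j$ is integral, since it is flat with integral generic fibre. Its generic point is $(x,w_j)$, so its image in $\mathbb P^N$ is $Y_{j+1}$. Hence $Y_{j+1}$ has bounded degree and is defined over $G_j$. In particular $H_{j+1}=O(H_j)$. Moreover $\dim Y_{j+1}>\dim Y_j$: otherwise $Y_j$ would be the base change of $Y_{j+1}$, and $Z_j$ would be a point.

The construction therefore stops at some index $J\le N$, with a constant field $\ell$ satisfying
$$\operatorname{td}\ell=o(H_J)+O(t). \tag{2}$$
Put $Y=\operatorname{Loc}(x/\ell)$, whose base change is $Y_J$. Let $M'$ be the corresponding covering subfamily. If $J=0$, then $\dim M\le\operatorname{td}\ell=o(d)$, contrary to hypothesis. So $r=\dim Y\ge1$.

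### Step 2. A smooth model

Let $F=\mathbf k(w_J)\subset\mathbf K_\ell$, and let $Y_F$ be the model of $Y$ over $F$. Choose $f:U\to W$ for $Y_F$ as in §3. The inclusions $F\subset F(x)\subset\mathbf K$ give morphisms $w:B_\ell\to W$ and $\tilde x:B_\Omega\to U$.

Write $D_U=\sum D_\alpha$, with local equations $\zeta_\alpha$, and put $\Delta_\alpha=\tilde x^*D_\alpha$. Since $\Delta_\alpha\le w^*D_W$, the divisor $\Delta_\alpha$ is defined over $\ell$. Let $\tau_\alpha$ be the canonical section of $\mathcal O(\Delta_\alpha)$. Put $\mathcal E=\tilde x^*T_f$. Explicitly,
$$\mathcal E=\{v\in\tilde x^*T_U:\ df(v)=0,\ \ d\zeta_\alpha(v)\equiv0 \bmod\Delta_\alpha\text{ for all }\alpha\}. \tag{3}$$

Let $U^\circ\to U\times B_\ell$ parametrize tuples of isomorphisms $\mathcal O(\Delta_\alpha)\to\mathcal O(D_\alpha)$ that match the canonical sections. Locally it is given by $\zeta_\alpha=\tau_\alpha u_\alpha$ with $u_\alpha\in\mathbb G_m$. The $\zeta_\alpha$ vanishing at a point are part of an étale coordinate system on $U$. Replacing them by the $u_\alpha$ gives étale coordinates on $U^\circ$ over $B_\ell$. So $U^\circ$ is smooth over $B_\ell$. Since $du_\alpha/u_\alpha=d\zeta_\alpha/\zeta_\alpha$, its relative tangent bundle is the pullback of $T_U(-\log D_U)$.

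Define $W^\circ$ in the same way, using $w$ and the components of $D_W$. Then $f$ induces a morphism $U^\circ\to W^\circ$, which is smooth with relative tangent bundle $T_f$. The maps $w$ and $\tilde x$ lift canonically to sections of $W^\circ$ and $U^\circ$. Put
$$\mathcal Y=U^\circ\times_{W^\circ}B_\ell .$$
This scheme is smooth and quasi-projective over $B_\ell$. By transfer, its generic fibre is a resolution of $Y$. The map $\tilde x$ gives a section with $\tilde x^*T_{\mathcal Y/B}=\mathcal E$. The closure of this section in $\operatorname{Sec}(\mathcal Y/B_\ell)$ dominates $M'$, so
$$\dim M'\le h^0(\mathcal E). \tag{4}$$

### Step 3. Freeness

The generic fibre of $\mathcal E$ is $T_xY$. Put $\mathcal E_j=\mathcal E\cap T_xY_j$, so that $0=\mathcal E_0\subset\dots\subset\mathcal E_J=\mathcal E$.

**Claim.** For each $j<J$, we have $\mu^{\min}(\mathcal E_{j+1}/\mathcal E_j)\ge\eta H_j$ for some fixed $\eta>0$.

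Since $t=o(H_j)$ for $j<J$, the claim implies $\mu^{\min}(\mathcal E)\ge2t$. This is conclusion (1) of the theorem.

To prove the claim, put $H=H_j$ and $s=\dim Z_j$. The height of $x$ may be much larger than $H$. We will apply Proposition 6 to $w_j$ together with a finite jet of $x$ of length $O(H)$.

*Tangent spaces.* Let
$$G=F\cdot G_j\subset\mathbf K_{\ell_{j+1}},\qquad F'=G(w_j)\subset\mathbf K_{\ell_j},\qquad E'=F'(x).$$
All elements of $F'$ have height $O(H)$. Over $G$, the points $w_j$ and $x$ are generic in $Z_j$ and $Y_{j+1}$. Over $F'$, the point $x$ is generic in $Y_j$. In particular, the functions $\phi_1,\dots,\phi_s$ of Lemma 4 form a transcendence basis of $F'/G$.

Let $\Theta=\operatorname{Der}_G(E',\mathbf K)$. Since these fields have characteristic $0$, the map $d\phi:\Theta\to\mathbf K^s$ is surjective with kernel $\operatorname{Der}_{F'}(E',\mathbf K)$. The map $dx$ sends $\Theta$ onto $T_xY_{j+1}$ and sends this kernel onto $T_xY_j$. So there is a surjection
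$$\Lambda:\mathbf K^s\to T_xY_{j+1}/T_xY_j\quad\text{with}\quad\Lambda\circ d\phi=dx\ \text{ on }\Theta. \tag{5}$$

Choose smooth projective models $U'$ of $E'$ and $W'$ of $F'$ over $\mathbf k$, with morphisms $f':U'\to W'$, $\psi:U'\to U$ and $W'\to W$. Let $x'$ and $w'$ be the maps from $B_\Omega$ to $U'$ and $W'$. Fix generators $\gamma_1,\gamma_2,\dots$ of $G/\mathbf k$. Then $\Theta$ is the subspace of $T_{x'}U'$ killed by the $d\gamma_\beta$. In this form, (5) transfers to almost all $i$.

*Truncation.* Embed $W'\subset\mathbb P^l$ and $U'\subset\mathbb P^m\times\mathbb P^l$, so that $f'$ is the second projection. Consider the two sheaves
$$\mathcal O_{\psi^*D_U}\qquad\text{and}\qquad\operatorname{coker}\bigl(T_{U'}\otimes\mathcal O(-\psi^*D_U)\to f'^*T_{W'}\bigr).$$
By generic smoothness over $\mathbf k$, both are supported over a proper closed subset of $W'$. Choose a form $\sigma$ on $\mathbb P^l$, nonzero on $W'$, that annihilates both.

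Let $\mathcal L=w'^*\mathcal O(1)$, and let $\omega\in H^0(\mathcal L)^{l+1}$ be the coordinates of $w'$. Put $\Delta=\operatorname{div}\sigma(\omega)$. Then $\mathcal L$ and $\Delta$ have degree $O(H)$, and
$$\textstyle\sum\Delta_\alpha\le\Delta,\qquad w'^*T_{W'}(-\Delta)\subset df'\bigl(x'^*T_{U'}(-\sum\Delta_\alpha)\bigr). \tag{6}$$

Take a line bundle $\mathcal N$ on $B$ of degree $2\deg\Delta+2g$. Line bundles on the finite scheme $2\Delta$ are trivial, and $H^1(\mathcal N(-2\Delta))=0$. So there is $y\in H^0(B_\Omega,\mathcal N)^{m+1}$ such that $(y,\omega)$ represents $x'$ on $2\Delta$.

Write $\gamma_\beta=\Gamma_\beta/\Gamma_0$ and $\phi_\lambda=A_\lambda/A_0$ as ratios of forms on $\mathbb P^l$. There are sections $u_Q$ and $u_{\alpha,R}$ of line bundles of degree $O(H)$ such that:

- **(a)** $I(\omega)=0$, for $I$ in a finite set of generators of the ideal of $W'$;
- **(b)** $\Gamma_\beta(\omega)=\gamma_\beta\,\Gamma_0(\omega)$, for all $\beta$;
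- **(c)** $Q(y,\omega)=\sigma(\omega)^2u_Q$, for $Q$ in a finite set of generators of the ideal of $U'$;
- **(d)** $R(y,\omega)=\tau_\alpha u_{\alpha,R}$, for $R$ in a finite set of generators of the ideal of the subscheme $\psi^*D_\alpha$.

Regard these as equations $P(z)=0$ in $z=(\omega,y,u)$, with $\gamma_\beta$ and $\tau_\alpha$ as coefficients. These coefficients are defined over $\ell_{j+1}$. In (b) we clear the denominator of $\gamma_\beta$, which has degree $O(H)$. After enlarging $\ell_{j+1}$ by transcendence degree at most $g$, the bundle $\mathcal L$ is defined over it too. So $P$ is a polynomial map of small bundles.

Lemma 4(a) provides $n\asymp H$ interpolation points avoiding the zeros of $A_0(\omega)$. Over the enlarged field, the values $\phi_\lambda(b_\nu)$ have transcendence degree at least $ns-g$. By Proposition 6, the sheaf $\mathcal J=d\Phi_z(\ker dP_z)$ has rank $s$, and $\mu^{\min}(\mathcal J)\ge n-o(H)$.

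*Lifting tangent vectors.* Let $\dot z=(\dot\omega,\dot y,\dot u)$ be a local section of $\ker dP_z$. By (a) and (b), $\dot\omega$ defines a section $v$ of $w'^*T_{W'}$ killed by all the $d\gamma_\beta$.

Because of the square in (c), we have $dQ(\dot y,\dot\omega)\equiv0\bmod\Delta$ for every $Q$. Since $U'$ is smooth, $(\dot y,\dot\omega)$ defines a section of $x'^*T_{U'}|_\Delta$. Lift it locally to a section $\tilde v$ of $x'^*T_{U'}$. Then $df'(\tilde v)\equiv v\bmod\Delta$. By (d), also $d(\psi^*\zeta_\alpha)(\tilde v)\equiv0\bmod\Delta_\alpha$.

By (6), we may add to $\tilde v$ a section vanishing on $\sum\Delta_\alpha$, so as to obtain $df'(\tilde v)=v$ exactly. The congruences modulo $\Delta_\alpha$ are unchanged. Now $\tilde v\in\Theta$, and since $F\subset G$, description (3) shows that $d\psi(\tilde v)\in\mathcal E_{j+1}$. Moreover $d\phi(\tilde v)=d\Phi_z(\dot z)$.

By (5), $\Lambda$ therefore restricts to a generically surjective map $\mathcal J\to\mathcal E_{j+1}/\mathcal E_j$. Hence $\mu^{\min}(\mathcal E_{j+1}/\mathcal E_j)\ge\mu^{\min}(\mathcal J)\ge n-o(H)$. This proves the claim.

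### Step 4. The inequality

By Step 3, $H^1(\mathcal E)=0$. So (2), (4) and Riemann–Roch give
$$\dim M=\dim M'+\operatorname{td}\ell\le-K_f\cdot\tilde x+o(H_J)+O(t). \tag{7}$$
Choose an ample divisor $A$ on $W$ with $A\cdot w\ge H_J$. For each fixed positive rational $a\ge a(Y_F)$, Proposition 2 gives a fixed $\delta>0$ with $-K_f\cdot\tilde x\le ad-\delta H_J$. Therefore
$$\dim M+\tfrac\delta2H_J\le ad+O(t). \tag{8}$$

Since $\dim M\ge\varepsilon d$ and $t=o(d)$, every such $a$ is at least $\varepsilon$. So $a(Y_F)\ge\varepsilon$. By Lemma 1, $a(Y)=a(Y_F)$ is a fixed positive rational number, and from now on we take $a=a(Y)$.

The Chow form of $Y$ is defined over $F$, so $h(Y)=O(H_J)$. By (2), $\operatorname{codim}M'=O(H_J+t)$. Thus (8) gives conclusion (2) of the theorem.

### Step 5. Adjoint rigidity

Suppose $\dim M\ge ad-t$. Then (8), (2) and (7) give, in turn,
$$H_J=O(t),\qquad\operatorname{td}\ell=O(t),\qquad(K_f+aL)\cdot\tilde x=O(t).$$

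Assume that $Y_F$ is not adjoint rigid. Then for some fixed $m_1$ and $m_2$, the divisor $m_1(K_f+aL)+m_2f^*A$ has two sections whose ratio $\chi\in F(x)$ is a nonconstant function on $Y_F$. Its height satisfies
$$h(\chi)\le m_1(K_f+aL)\cdot\tilde x+m_2\,A\cdot w=O(t).$$
By (1), there is a constant field $\ell'\supset\ell$ with $\operatorname{td}\ell'=O(t)$ and $\chi\in\ell'(B)$. Then
$$\dim\operatorname{Loc}(x/\ell')<\dim Y\le\dim\operatorname{Loc}(x/\ell_*),$$
which contradicts the choice of $\ell_*$. So $Y_F$ is adjoint rigid, and so is $Y$, by Lemma 1. This proves Theorem A. ∎

## 7. Proofs of Theorems B and C

**Lemma 7.** Fix $N$, $e$, $c_0$ and a rational number $a>0$. There is a constant $c_1$ with the following property. Let $K$ be any field of characteristic $0$ or larger than $c_1$. Let $X\subset\mathbb P^N_K$ be smooth and geometrically integral, of degree at most $e$, with $a(X)\le a$.

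Then there are a proper closed subset $X^{\rm exc}\subset X$ and a closed subscheme $S\subset\operatorname{Hilb}(X)$ of finite type, possibly empty, whose universal family is finite étale over $X\setminus X^{\rm exc}$, such that the following holds. Let $Y\not\subset X^{\rm exc}$ be a geometrically integral subvariety of $X$ over any extension of $K$. Suppose $Y$ has positive dimension, degree at most $c_0$, and a resolution. Then $a(Y)\le a$. If equality holds and $Y$ is adjoint rigid, then $[Y]\in S$.

*Proof.* First let $\operatorname{char}K=0$. Taking Galois conjugates at the end, we may assume that $K$ is algebraically closed. By (F2), the varieties $Y$ are parametrized by a scheme of finite type. Let $T$ be an irreducible locally closed subset of it.

If the family over $T$ does not dominate $X$, add the closure of its image to $X^{\rm exc}$. Otherwise (F6) and Lemma 1 show that $K_{\tilde Y}+aL$ is $\mathbb Q$-effective on the generic member. It is then $\mathbb Q$-effective on all members over a dense open subset of $T$. Noetherian induction proves the first assertion.

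If $a(X)<a$, apply the first assertion with a smaller $a$ and take $S=\emptyset$. If $a(X)=a$, take $S$ from (F6), with its reduced structure, and enlarge $X^{\rm exc}$ accordingly. This handles subvarieties defined over $K$. Those defined over extensions reduce to this case by specialization, using Lemma 1.

Now suppose there are counterexamples $X_i/K_i$ whose characteristics tend to infinity. They are the transfer of a variety $X$ over the ultraproduct, and $a(X)\le a$ by Lemma 1. Transfer the pair $(X^{\rm exc},S)$ just constructed for $X$. By assumption, some $Y_i$ violates the conclusion for the transferred pair. The $Y_i$ have bounded degree, so they come from a subvariety $Y$ of $X$ over an extension field. By Lemma 1, and because $\mathbb Q$-effectivity spreads out, $Y$ violates the conclusion in characteristic $0$. This is a contradiction. ∎

### Proof of Theorem B

Put $N=2n+1$. An embedding as in the statement exists by general projection, since $K$ is infinite. Let $\mathcal X'$ be the closure of $X$ in $\mathcal X\times\mathbb P^N$. Every section of $\pi$ lifts to $\mathcal X'$.

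On the generic fibre of $\mathcal X'$, the line bundle $\mathcal O(1)\otimes\omega_{\mathcal X/B}^{m}$ is trivial and the map $\Omega^1_{\mathbb P^N}\to\Omega^1_{\mathcal X'/B}$ is surjective. So there is an effective divisor $\Sigma$ on $B$ that bounds the zeros and poles of a trivialization and annihilates the cokernel. For every section $C$ of anticanonical degree $d$, with associated map $x:B\to\mathbb P^N$, we obtain
$$|h(x)-md|\le\deg\Sigma,\qquad (x^*T_{\mathbb P^N}\cap T_xX)(-\Sigma)\subset T_{\mathcal X/B}|_C. \tag{9}$$
Put $\kappa=\deg\Sigma+ng+1$. A component of $\operatorname{Sec}(\mathcal X/B)$ has dimension at least $d+n(1-g)\ge d-\kappa$.

Let $M$ be as in the theorem. It is birational to a family of maps $B\to\mathbb P^N$ of some degree $d'$. By (9), $|d'-md|\le t$ and $\dim M\ge d'/m-2t$. Let $c_0$ be the constant of Theorem A for $N$ and $\varepsilon=1/(2m)$. If $c$ is large in terms of $c_0$ and $m$, Theorem A applies with $2t$ in place of $t$. It gives $M'$ and $Y\subset X_{\ell(B)}$.

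If $Y=X_{\ell(B)}$, then $\tilde x^*T_{\mathcal Y/B}$ is a subsheaf of full rank in $x^*T_{\mathbb P^N}\cap T_xX$. By (9), $\mu^{\min}(T_{\mathcal X/B}|_C)\ge4t-t\ge2g$. Then $C$ would be relatively free. So $Y$ is a proper subvariety.

Conclusion (2) of Theorem A gives
$$\Bigl(\frac1m-a(Y)\Bigr)d'+\frac{h(Y)+\operatorname{codim}M'}{c_0}\le2(c_0+1)t. \tag{10}$$
If $a(Y)<1/m$, the first term is at least $d'/(mc_0)$, by the bound on the denominator of $a(Y)$. This is impossible when $c$ is large. Hence $a(Y,-K_X)=m\,a(Y)\ge1$.

If equality holds, then (10) bounds $h(Y)$ and $\operatorname{codim}M'$ by $ct$, and conclusion (3) of Theorem A shows that $Y$ is adjoint rigid. The last paragraph of Theorem B is Lemma 7 with $a=1/m$. ∎

### Proof of Theorem C

Let $c_0$ be the constant of Theorem A for $N$ and $\varepsilon=a$, and take $X^{\rm exc}$ from Lemma 7.

(1) Let $M$ be an irreducible family, over $\bar k_0$, of points of $X\setminus X^{\rm exc}$ of height $d$. If $d<c_0(g+1)$, the trivial bound $\dim M\le(N+1)(d+1)+g$ suffices. If $\dim M<ad$, there is nothing to prove.

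Otherwise apply Theorem A with $t=g+1$. The resulting $Y$ lies in $X$ but not in $X^{\rm exc}$. So $a(Y)\le a$, and $\dim M\le ad+c_0(g+1)$.

(2) Let $c_2$ be a constant for which part (1) holds. There are at most $(1+\sqrt q)^{2g}\le q^{3g}$ line bundles $\mathcal L$ of degree $d$ on $B$. Fix one. The affine space $H^0(\mathcal L)^{N+1}$ has dimension at most $(N+1)(d+1)$.

Over $\overline{\mathbb F_q(B)}$, the variety $X$ is cut out set-theoretically by forms of degree at most $e$. Expanding in an $\bar{\mathbb F}_q$-basis of that field, we see that the tuples satisfying these equations form a closed set defined by equations of degree at most $e$.

Consider a component of this set containing a tuple that has no common zero and defines a point outside $X^{\rm exc}$. Both conditions are open, so by part (1) the component has dimension at most $ad+c_2(g+1)+1$. By (F1), the number of points of $X\setminus X^{\rm exc}$ of height exactly $d$ is at most
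$$q^{3g}\cdot e^{(N+1)(d+1)}\cdot q^{ad+c_2(g+1)+1}.$$
Summing over the heights gives a geometric series with ratio at least $2^a$. Enlarging $c$ absorbs the remaining constants. ∎

## References

- **[AK]** D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).
- **[BCHM]** C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- **[BLRT]** R. Beheshti, B. Lehmann, E. Riedl, S. Tanimoto, *Rational curves on del Pezzo surfaces in positive characteristic*, arXiv:2110.00596.
- **[BM]** V. Batyrev, Yu. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. 286 (1990).
- **[BS]** T. Browning, W. Sawin, *Free rational curves on low degree hypersurfaces and the circle method*, Algebra Number Theory 17 (2023).
- **[Cub]** *Rational curves on cubic hypersurfaces in positive characteristic*, arXiv:2604.26556.
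- **[Fu]** O. Fujino, *Notes on the weak positivity theorems*, Adv. Stud. Pure Math. 74 (2017).
- **[Gl]** J. Glas, *Linear growth and moduli spaces of rational curves*, arXiv:2505.07645.
- **[HB]** D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).
- **[HS]** J. Heintz, C.-P. Schnorr, *Testing polynomials which are easy to compute*, Proc. 12th ACM STOC (1980).
- **[JLR]** E. Jovinelly, B. Lehmann, E. Riedl, *Finding large families of rational curves through Bend-and-Break*, arXiv:2608.27696.
- **[Kl]** S. Kleiman, *Les théorèmes de finitude pour le foncteur de Picard*, SGA 6, Exposé XIII.
- **[LRT]** B. Lehmann, E. Riedl, S. Tanimoto, *Non-free sections of Fano fibrations*, arXiv, January 2023.
- **[LRT2]** B. Lehmann, E. Riedl, S. Tanimoto, *Non-free curves on Fano varieties*, arXiv:2304.05438.
- **[LST]** B. Lehmann, A. K. Sengupta, S. Tanimoto, *Geometric consistency of Manin's conjecture*, Compos. Math. 158 (2022).
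- **[LT]** B. Lehmann, S. Tanimoto, *Geometric Manin's conjecture in characteristic p*, arXiv:2601.09227.
- **[Sh]** T. Shioda, *An example of unirational surfaces in characteristic p*, Math. Ann. 211 (1974).
- **[Ta]** S. Tanimoto, *On the linear growth conjecture for del Pezzo fibrations*, arXiv:2612.11080.
- **[Vi]** E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).
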